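# Weak disorder and bound pairs: bi-particle localized states at every binding attraction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ground state of the three-dimensional attractive Hubbard model with hopping $t$, interaction $U$ and site disorder $W$. For every attraction that binds two fermions, and for arbitrarily small $w=W|U|/t^2$, we prove that pair correlations decay exponentially and that the charge of an added pair is exponentially localized. This holds at all densities up to $w^4/\ln^{25}(1/w)$. Apart from the logarithm, this is the predicted critical density of the superconductor-insulator transition. It lies far above the estimated density $(W/t)^6$ at which free fermions become metallic.

---

How disorder turns a superconductor into an insulator is an old question. Arguments based on Anderson's theorem suggest that superconductivity survives at least as long as the one-particle states at the Fermi level are extended [1]. Srinivasan and Shepelyansky found otherwise in quantum Monte Carlo simulations of the attractive Hubbard model on lattices of up to $12\times12$ sites [2]. An added pair was localized although the free Fermi-level state filled the sample. They called this the phase of bi-particle localized states (BLS) and conjectured that it also exists in three dimensions.

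Numerical work on small three-dimensional samples [3] and on the two-body problem [4] supports the conjecture. For dilute bosons in weak disorder, Falco, Nattermann and Pokrovsky predicted an insulator below a density proportional to the fourth power of the disorder [5]. Related estimates for fermion pairs appear in [6]. Rigorous localization is known for a fixed number of particles [7], for one particle near the band edge [8], and at positive density for certain chains [9]. We know of no proof for a three-dimensional gas of pairs in which the disorder is weak even compared with the pair bandwidth $t^2/|U|$.

Here we prove that *the BLS phase exists in three dimensions, at positive density and arbitrarily weak disorder, for every attraction above the two-body binding threshold*. Neither $|U|/t$ nor $W|U|/t^2$ has to be large.

On the torus $\Lambda=(\mathbb Z/L\mathbb Z)^3$ the Hamiltonian is

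$$H=-t\sum_{\langle xy\rangle,\sigma}(c^\dagger_{x\sigma}c_{y\sigma}+{\rm h.c.})+W\sum_x\omega_xn_x+U\sum_xb_x^\dagger b_x,\qquad b_x=c_{x\downarrow}c_{x\uparrow}. \tag{1}$$

Here $U<0$, and the $\omega_x$ are independent and uniform on $[-\frac12,\frac12]$. Two fermions bind on the clean lattice when $|U|>u_ct$, where

$$\frac1{u_c}=\int\frac{d^3k}{(2\pi)^3}\,\frac1{12-4\sum_i\cos k_i},\qquad u_c\approx7.91 .$$

Let $\Psi_N$ be the ground state with an even number $N$ of fermions. As in [2], we consider the charge of an added pair and its inverse participation ratio,

$$\delta\rho_x=\langle n_x\rangle_{N+2}-\langle n_x\rangle_N,\qquad \xi_N=\Big[\sum_x(\delta\rho_x/2)^2\Big]^{-1}.$$

Distances are measured in the sup norm.

**Theorem.** *Fix $u_0>u_c$. There are $w_0,c>0$ with the following property. Let $|U|\ge u_0t$ and $0<w=W|U|/t^2\le w_0$, and put*

$$n_*=w^4/\ln^{25}(1/w),\qquad R_L=\exp[(\ln\ln L)^3].$$

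*With probability tending to one as $L\to\infty$, uniformly in $U$ at fixed $w$, the following hold simultaneously for all even $N\le n_*L^3$.*

*(a) $0\le\langle b_x^\dagger b_y\rangle_N\le e^{-cw^2|x-y|}$ whenever $|x-y|\ge R_L$.*

*(b) There is a site $z_N$ such that $|\delta\rho_x|\le e^{-cw^2|x-z_N|}$ whenever $|x-z_N|\ge R_L$. In particular, $\xi_N\le9R_L^3=L^{o(1)}$.*

The comparison with free fermions can be made rigorous when $|U|$ grows as $W\to0$. Yang and Yin proved complete delocalization, $\|\psi\|_\infty^2\le L^{-3+\varepsilon}$ with high probability, for eigenvectors with energy in a compact subset of $(-6t,6t)$, provided $L^{-1/2+\varepsilon}\le W/t\le L^{-\varepsilon}$ [10]. Fix any $w\le w_0$ and any density $0<n\le n_*$, and take $W=tL^{-1/3}$. The free Fermi level then converges to an interior point of the band. With probability tending to one, the same sample has

$$\xi_N\ge L^{3-\varepsilon}\ \text{ at }U=0,\qquad \xi_N\le L^{o(1)}\ \text{ at }U=-wt^2/W .$$

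We turn to the proof. The square root of the pair propagator obeys the same resolvent inequality as a one-particle Green function, which permits a multiscale analysis. The analysis starts from regions that contain no particles, and these are controlled by the two-body problem. The remaining task is to show that the rare occupied regions hold enough pairs.

Set $t=1$ and $u=|U|$. Positive constants $c,C$ depend only on $u_0$ and may change from line to line. Throughout, $w$ is small and $L$ is large given $w$.

Let $\mathcal A$ be the adjacency matrix. Define $\mu_0<-6$ by $\frac u2(-\mathcal A-\mu_0)^{-1}(0,0)=1$ on $\mathbb Z^3$. Then $cu\le|\mu_0|-6\le Cu$. For a real potential $v$, put

$$h_v=-\mathcal A-\mu_0+v/u,\qquad \mathcal H(v)=u\sum_{x,y,\sigma}h_v(x,y)c^\dagger_{x\sigma}c_{y\sigma}-u^2\sum_xb_x^\dagger b_x .$$

Thus $\mathcal H(w\omega-e)=u(H-\mu N)$ with $\mu=\mu_0+e/u$, and we call $e$ the chemical potential.

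By Lieb's theorem and its proof [11], the ground state $\Psi_N$ of each sector $N_\uparrow=N_\downarrow$ is unique, and its matrix of coefficients is positive definite. Hence $\langle\Psi_{N+2k}|b^\dagger_{x_1}\cdots b^\dagger_{x_k}|\Psi_N\rangle\ne0$ for distinct sites. We choose signs so that $a_x=\langle\Psi_N|b_x|\Psi_{N+2}\rangle>0$.

Expanding a Trotter product in the interaction writes the trace over a sector $(N_\uparrow,N_\downarrow)$ as a positive combination of products of two spinless traces. By Cauchy-Schwarz, the energy of that sector is at least the mean of those of $(N_\uparrow,N_\uparrow)$ and $(N_\downarrow,N_\downarrow)$. So the ground state of $\mathcal H(v-e)$ on Fock space is a single $\Psi_N$, except at finitely many *transition points* $e$.

Away from these points, define, with imaginary-time evolution under $\mathcal H$,

$$g(x,y;\tau)=\langle{\rm T}\,b_x(\tau)b_y^\dagger(0)\rangle^{1/2},\qquad\Gamma(x,y)=\int_{\mathbb R}g(x,y;\tau)\,d\tau .$$

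The expectation is nonnegative, as the next proof shows. It is symmetric in $x,y$ and at most one. If $e$ is at distance at least $\delta$ from all transition points, adding or removing a pair costs at least $2\delta$, so $\Gamma\le2/\delta$.

**Lemma 1.** *For two potentials $v_1,v_2$ with unique ground states,*

$$g_1(x,y;\tau)\le g_2(x,y;\tau)+\sum_z|v_1-v_2|_z\int g_2(x,z;\tau-s)\,g_1(z,y;s)\,ds. \tag{2}$$

*Consequently $\Gamma_1\le\Gamma_2+\Gamma_2|v_1-v_2|\Gamma_1$ entrywise.*

The proof uses a Lee-Yang property in the pair field, of the kind established in [12], and the exchange inequality of Anari *et al.* [13].

*Proof.* Call a polynomial stable if it has no zero when all variables have positive real part. Let $P=\sum Z(I,J)X^IY^J$, summed over sets with $|I|=|J|$, be stable, with $Z\ge0$ and $Z(\emptyset,\emptyset)>0$. For $i\in I$ the exchange inequality reads

$$\sqrt{Z(\emptyset,\emptyset)Z(I,J)}\le\sum_{j\in J}\sqrt{Z(i,j)\,Z(I\setminus i,J\setminus j)} . \tag{3}$$

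We recall the argument, assuming $Z(I,J)>0$. Put $X_i=1$, $X_{i'}=\zeta$ for the other $i'\in I$, and $Y_j=c_j\zeta$ with $c_j>0$ for $j\in J$. Set all other variables to zero. This gives a polynomial $\sum p_l\zeta^l$ of odd degree $d$ whose roots lie in ${\rm Re}\,\zeta\le0$. One root $-\varrho$ is real, so $p_1/p_0\ge1/\varrho$ and $p_{d-1}/p_d\ge\varrho$. Optimizing $p_0p_d\le p_1p_{d-1}$ over the $c_j$ gives (3).

Now take a Trotter product at inverse temperature $\beta$, with step $\Delta\tau$, for the free system with potential $v_2$. Insert operators $b$ at a set $I$ of positions and $b^\dagger$ at a set $J$. The two spin traces are equal, so Wick's theorem gives the normalized trace as $\det(G_{IJ})^2$, with $G$ a real matrix of contractions. For every real $G$,

$$\sum_{I,J}\det(G_{IJ})^2X^IY^J=\det(1+XGYG^{\sf T})$$

is stable, because $X^{-1}+GYG^{\sf T}$ has positive definite Hermitian part.

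An interaction factor $1+\gamma b^\dagger b$ with $\gamma>0$ is included by applying $1+\gamma\partial_{X_i}\partial_{Y_j}$ and then setting $X_i=Y_j=0$. Both operations preserve stability [14]. So (3) holds for the interacting amplitudes.

Changing $v_2$ to $v_1$ inserts factors $(1+\vartheta n_{z\uparrow})(1+\vartheta n_{z\downarrow})$, with $\vartheta=e^{-\Delta\tau(v_1-v_2)_z}-1$. Give each nontrivial factor its own adjacent positions $i,j$, and replace the contraction $G_{ij}=\langle c_z^\dagger c_z\rangle$ by $G_{ij}+1/\vartheta$. A squared minor containing both row $i$ and column $j$ is then $\vartheta^{-2}$ times the amplitude with that factor inserted. A minor containing only one of them does not see the change.

Apply (3) with $I$ consisting of $x$ and all these rows, $J$ consisting of $y$ and all these columns, and $i=x$. Divide by the square roots of the two partition functions and multiply by $\prod|\vartheta|$. The left side becomes $g_1(x,y)$. The term $j=y$ becomes $g_2(x,y)$. Every other term becomes $|\vartheta|\,g_2(x,z)g_1(z,y)$, with one Trotter factor omitted in $g_1$.

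Let $\Delta\tau\to0$ and then $\beta\to\infty$. Dominated convergence applies, because the finite-system gaps give exponential decay on $|\tau|\le\beta/2$. ∎

**Lemma 2.** *Almost surely, every transition of $\mathcal H(w\omega-e)$ leads from some $\Psi_N$ to $\Psi_{N+2}$, and no third sector is degenerate with them. If it occurs at $\hat e_N$, then*

$$\Gamma(x,y)=\frac{\sqrt{a_xa_y}}{\hat e_N-e}+O(1)\quad(e\uparrow\hat e_N),\qquad|\delta\rho_x|\le2a_x . \tag{4}$$

*Proof.* Let $\Psi_N$ be the unique ground state, and let $\Delta_k$ be the cost of adding $k$ pairs. Iterating (3) bounds the square root of a $k$-pair propagator by $k!\,e^{-k\Delta_1\tau/2}$. The overlaps with $\Psi_{N+2k}$ are nonzero, so $\Delta_k\ge k\Delta_1$. Hence $\Delta_1=0$ at the next transition.

The sector energies are real analytic in the potential. They are strictly convex in $N$ when the site energies are widely separated. So almost surely no three of them are collinear, which proves the first claim. The spectral representation then gives the first formula in (4).

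By Lemma 1, $1/\Gamma(x,x)$ is $1$-Lipschitz in $v_x$. Change $v_x$ by $s$. This moves $\hat e_N$ by $s\,\delta\rho_x/2+O(s^2)$. Choose $e$ a distance $|s|$ below the smaller of the two transition points, and use $1/\Gamma(x,x)=(\hat e_N-e)/a_x+O(s^2)$ for both systems. Letting $s\to0$ gives $|\delta\rho_x|\le2a_x$. ∎

We next describe a single pair. From now on $\|v\|_\infty\le Cw$. Define the Birman-Schwinger matrices

$$K(x,y)=u\int_0^\infty e^{-sh_v}(x,y)^2\,ds,\qquad M(v)=u^2(1-K).$$

We use them on $\mathbb Z^3$, on tori, and on cubes $Q$ with the hopping restricted to $Q$. In the last case we write $M_Q$.

Expansion in lattice paths gives

$$0\le e^{-sh_v}(x,y)\le Cs^je^{-cus-c|x-y|},$$

with $j=0$ for $x=y$ and $j=1$ otherwise. It also gives the lower bound $s^je^{-Cus}$ for equal or neighboring sites. Integration over $s$, with Duhamel's formula for the derivative, yields the following bounds uniformly in $u$.

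* **(P1)** $K(x,x)\le C$. For $x\ne y$, $0\le-M(x,y)\le Ce^{-c|x-y|}$, and $-M(x,y)\ge c$ for neighbors.
* **(P2)** $0\le\partial M(x,y)/\partial v_z\le Ce^{-c|x-z|-c|y-z|}$, and $\partial M(z,z)/\partial v_z\ge c$.
* **(P3)** If two systems agree within distance $R$ of $x$, their rows $M(x,\cdot)$ differ by at most $Ce^{-cR}$ in $\ell^1$. Also $\langle f,M_Qf\rangle\ge\langle f,Mf\rangle$ for $f\ge0$ supported in $Q$.

In finite volume the lowest eigenvector of $M(v-e)$ is therefore positive. Its eigenvalue decreases with $e$ at a rate between $c$ and $C$. On $\mathbb Z^3$ the definition of $\mu_0$ says $M(0)1=0$, so $\langle f,M(0)f\rangle\ge c\|\nabla f\|_2^2$.

We shall use partitions of unity $\sum_j\chi_j^2=1$ *at scale $R$*. These have bounded overlap, $|\nabla\chi_j|\le C/R$, and each $\chi_j$ supported in the middle half of a cube of side $R$. By (P1),

$$\Big|\langle f,Mf\rangle-\sum_j\langle\chi_jf,M\chi_jf\rangle\Big|\le CR^{-2}\|f\|_2^2 . \tag{5}$$

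The next lemma is a pair analogue of the Hoffmann-Ostenhof inequality; see [15] for that inequality and for a related stability result.

**Lemma 3.** *Every state satisfies $\langle\mathcal H(v)\rangle\ge\langle f,M(v)f\rangle$ for some $f:\Lambda\to[0,1]$, which vanishes only for the vacuum. If $M(v)\ge\Delta$ with $0<\Delta\le w$, the vacuum is the unique ground state and*

$$\Gamma(x,y)\le C\Delta^{-1}e^{-c\sqrt\Delta\,|x-y|}. \tag{6}$$

*Proof.* Let $\gamma$ be the real part of the spin-averaged one-body density matrix of a state $\Psi$. Put $\psi=\sqrt\gamma$ and $f_x=\psi(x,x)$. Let $q_s=e^{-s/\psi}\delta_x$, replacing $\gamma$ by $\gamma+\epsilon$ if it is singular and letting $\epsilon\to0$ at the end. Differentiating $c_\downarrow(q_s)c_\uparrow(q_s)$ gives

$$b_x=\int_0^\infty\big[c_\downarrow(\psi^{-1}q_s)c_\uparrow(q_s)+c_\downarrow(q_s)c_\uparrow(\psi^{-1}q_s)\big]ds .$$

We have $\|c_\sigma(q)\|=\|q\|_2$ and $\sum_\sigma\|c_\sigma(\psi^{-1}q)\Psi\|\le2\|q\|_2$. Hence $\|b_x\Psi\|\le2\int\|q_s\|_2^2\,ds=f_x$.

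Completing the square for the positive map $\psi\mapsto h_v\psi+\psi h_v$ gives $2\,{\rm Tr}\,h_v\psi^2\ge2u\|f\|_2^2-u\langle f,Kf\rangle$. Together these bounds prove the first claim, and with it the statement about the vacuum.

In the vacuum, $g=0$ for $\tau<0$. The two-body resolvent formula gives $\int g^2e^{2c\Delta\tau}d\tau=(KM^{-1})(x,y)$, evaluated at the potential $v-c\Delta$, where $M\ge\Delta/2$.

By (P1), conjugating $M$ with $e^{\kappa|\cdot-y|}$ changes its symmetric part by $O(\kappa^2)$. Hence $M^{-1}(x,y)\le C\Delta^{-1}e^{-c\sqrt\Delta|x-y|}$. Cauchy-Schwarz in $\tau$ gives (6). ∎

The scales of the problem are

$$\lambda=\ln(1/w),\qquad\ell=\lceil w^{-2}\rceil,\qquad\eta=\ell^{-2},\qquad r=\lfloor(w\lambda)^{-2}\rfloor .$$

The length $\ell$ is the Larkin length of a pair. Slightly below it, the pair wave function is flat. We prove this by a concentration bootstrap, similar in spirit to [16]. We use the standard fact that a $D$-Lipschitz function of $\omega$ deviates from its mean by more than $s$ with probability at most $2e^{-cs^2/D^2}$ [17].

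**Lemma 4.** *There is a nonrandom $\bar e$, with $|\bar e|\le2w/3$, such that on a torus of side $r$ the following holds with probability at least $1-e^{-c\lambda^2}$. The lowest eigenvalue $E$ and eigenvector $\varphi$ of $M(w\omega-\bar e)$ satisfy*

$$|E|\le Cr^{-2},\qquad\max\varphi\le3\min\varphi .$$

*Proof.* Let $\bar e$ be a median of the value of $e$ at which the lowest eigenvalue vanishes. The bound on $\bar e$ follows from (P2) and (P3).

Consider the potentials $s\omega-\bar e$ with $0\le s\le w$. Normalize $\theta_z=\ln\varphi_z$ to have zero sum, and let $\Theta=\max|\theta_z|$. Suppose that $\Theta\le1$. The identity

$$\langle F,(M-E)F\rangle=\tfrac12\sum_{x\ne y}|M(x,y)|\,\varphi_x\varphi_y\,(F_x/\varphi_x-F_y/\varphi_y)^2 \tag{7}$$

and Sobolev's inequality give $\langle F,(M-E)F\rangle\ge c\|F\|_6^2\ge cr^{-2}\|F\|_2^2$ for $F\perp\varphi$.

Put $q=(\delta_z-r^{-3})/\varphi$, so that $q\perp\varphi$, and let $F_\tau=e^{-\tau(M-E)}q$. The semigroup preserves positivity and fixes $\varphi$, so $\|F_\tau\|_1\le C$. Hölder's inequality then gives $\partial_\tau\|F_\tau\|_2^2\le-c\|F_\tau\|_2^{10/3}$. Thus $\|F_\tau\|_2\le C\tau^{-3/4}$, with exponential decay at rate $cr^{-2}$ beyond $\tau=r^2$. Integrating over $\tau$, we get $\|(M-E)^{-1}q\|_2\le C\sqrt r$.

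First-order perturbation theory gives $\partial\theta_z/\partial v_j=-\langle(M-E)^{-1}q,(\partial_jM)\varphi\rangle$. By (P2), on the set $\{\Theta\le1\}$,

$$\|\nabla_\omega\theta_z\|_2\le Cw\sqrt r\le C/\lambda,\qquad\|\nabla_\omega E\|_2\le Cwr^{-3/2}. \tag{8}$$

Take a Lipschitz cutoff $\chi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Then $\min(\Theta,1)$ and all $\theta_z\chi(\Theta)$ are globally $C/\lambda$-Lipschitz. The latter have mean zero, by translation invariance and $\sum\theta_z=0$. Concentration gives $\mathbb P(\frac18<\Theta\le\frac12)\le e^{-c\lambda^2}$.

The mean of $\min(\Theta,1)$ can therefore never equal $\frac14$, since that variable is itself concentrated. The mean is continuous in $s$ and vanishes at $s=0$, so it stays below $\frac14$. Hence $\mathbb P(\Theta>\frac12)\le e^{-c\lambda^2}$.

Finally, take $s=w$. Each of the sets $\{\pm E\ge0,\ \Theta\le\frac12\}$ has probability at least $\frac13$. With probability $1-e^{-c\lambda^2}$, the point $\omega$ is within distance $c\lambda$ of both. For small $c$ the connecting segments stay in $\{\Theta\le1\}$. So (8) gives $|E|\le Cw\lambda r^{-3/2}\le Cr^{-2}$. ∎

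Call a cube of side $r$ *regular* if Lemma 4 holds for the torus obtained by identifying its opposite faces. For $f$ supported in the middle half of a regular cube, (7), (P3) and Sobolev's inequality give

$$\langle f,M(w\omega-\bar e)f\rangle\ge c\|f\|_6^2-Cr^{-2}\|f\|_2^2 . \tag{9}$$

By (5), this extends to any $f$ whose support meets only regular cubes of a partition at scale $r$.

For a cube $Q$ of side $\ell$, let $e_Q$ be the chemical potential at which the lowest eigenvalue of $M_Q(w\omega-e)$ vanishes. Let $f_Q>0$ be the normalized eigenvector. With probability at least $1-e^{-c\lambda^2}$,

$$|e_Q-\bar e|\le Cr^{-2},\qquad\|f_Q\|_6^2\le Cr^{-2},\qquad\|f_Q\|_4^4\le Cr^{-3}. \tag{10}$$

Indeed, a cutoff of $\varphi$ in one regular cube is a trial function for the upper bound on $e_Q$, by (7). The lower bound and the $\ell^6$ bound follow from (9), (P2) and (P3). The last bound is Hölder's inequality.

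We can now choose a chemical potential at which few cubes are occupied but the density is large.

**Lemma 5.** *Let $p=\lambda^{-7}$, and fix a constant $C_1$. There is $e_*=\bar e+O(r^{-2})$ such that*

$$\mathbb P(e_Q<e_*+C_1\eta)\le p .$$

*With probability tending to one, every ground state of $\mathcal H(w\omega-e_*)$ has at least $cw^4\lambda^{-24}L^3$ particles.*

*Proof.* Let $e_*+C_1\eta$ be a $p$-quantile of $e_Q$. By (10), $e_*=\bar e+O(r^{-2})$. Call $Q$ a *well* if $e_Q\le e_*-\eta$ and (10) holds. We first show that wells have probability at least $cp^2$.

With probability $1-e^{-c\lambda^2}$, the average of $\frac14-\omega_x^2$ exceeds $\frac18$ on each block of side $\lceil\lambda\rceil$ in a tiling that covers $Q$. Also $\|\nabla f_Q\|_2^2\le Cw$, by (P2) and (P3). Poincaré's inequality on the blocks then gives $\sum_xf_Q(x)^2(\frac14-\omega_x^2)\ge c$.

Apply the map $\omega_x\mapsto\omega_x-\alpha(\frac14-\omega_x^2)$ on $Q$, with $\alpha=C_2\ell^{-3/2}$. By (P2) it lowers $e_Q$ by at least $cw\alpha$, which exceeds $(C_1+1)\eta$ for large $C_2$. So the image measure gives probability at least $p/2$ to $\{e_Q\le e_*-\eta\}$.

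The density of the image measure has second moment at most $(1+C\alpha^2)^{\ell^3}\le C$. By Cauchy-Schwarz, the original probability is at least $cp^2$. Imposing (10) changes it negligibly.

Next we fill a well. With $h=h_{w\omega-e_Q}$ on $Q$, let

$$\psi=u\int_0^\infty e^{-sh}\,{\rm diag}(f_Q)\,e^{-sh}\,ds .$$

This positive matrix has diagonal $f_Q$ and solves $h\psi+\psi h=u\,{\rm diag}(f_Q)$. The path bounds give $\|\psi\|\le C\|f_Q\|_\infty$ and

$$0\le\psi(x,y)\le Cu^{-j}e^{-c|x-y|}\,(e^{-c|\cdot|}*f_Q)(x), \tag{11}$$

with $j$ as before.

Put $S=\sqrt\nu\,\psi$ with $\nu=c\eta r^3$. Then $\|S\|^2\le C\eta r\le\frac14$. Take the BCS state with density matrix $S^2$ and pairing matrix $S\sqrt{1-S^2}$. Its energy at chemical potential $e_*$ is

$$-2(e_*-e_Q)\,{\rm Tr}\,S^2+u^2\sum_x\Big[S(x,x)^2-S^2(x,x)^2-\big(S\sqrt{1-S^2}\big)(x,x)^2\Big].$$

Let $\sigma=\sin\phi$ and $\sigma'=\sin\phi'$ be independent samples of the spectral measure of $S$ at $x$, and let $m_k$ be its moments. The bracket equals

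$$\mathbb E\,\sigma\sigma'[1-\cos(\phi-\phi')]\le2(m_1m_3-m_2^2)\le2S(x,x)\sum_{y,y'\ne x}S(x,y)S(y,y')S(y',x).$$

By (11), the last sum carries a factor $u^{-2}$. Hölder's inequality and ${\rm Tr}\,\psi^2\ge1$ now bound the energy by

$$-2\eta\nu+C\nu^2\|f_Q\|_4^4\le-c\eta^2r^3 .$$

Let $\Omega(e)$ be the ground energy of $\mathcal H(w\omega-e)$. Use these states in the wells among a family of disjoint cubes, and the vacuum elsewhere. The law of large numbers gives, with probability tending to one,

$$\Omega(e_*)\le-cp^2\eta^2r^3(L/\ell)^3 .$$

Now put $e_-=\bar e-C_3r^{-2}<e_*$, with $C_3$ large. Apply Lemma 3 and (5) at scale $r$. By (9) and (P2), regular cubes contribute nonnegatively, even after absorbing the error in (5). Each irregular cube contributes at least $-Cr^3$, since $0\le f\le1$. Hence $\Omega(e_-)\ge-e^{-c\lambda^2}L^3$ with probability tending to one.

The variational principle gives $N(e_*-e_-)\ge\Omega(e_-)-\Omega(e_*)$ for a ground state at $e_*$. Therefore

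$$N/L^3\ge cp^2\eta^2r^5\ell^{-3}\ge cw^4\lambda^{-24}.\qquad∎$$

We now carry out the multiscale analysis, following the scheme of [18], for $e\in\mathcal I=[-w,e_*+\eta]$.

To the box $B=B_R(x_0)$ of radius $R$ we attach a reference system on the whole torus. Its potential is $w\omega-e$ in $B$ and the constant $w(\omega_{x_0}+6)-e$ outside. We write $g_B,\Gamma_B$ for its propagators and $\mathcal T_B$ for its transition points. These depend only on the disorder in $B$. Using this low barrier, instead of cutting bonds, keeps all estimates uniform in $u$.

For $|e|\le4w$ the reference potential is at least $w-6w1_B$. Lemma 3 and (P2) bound the ground energy below by $-Cw|B|$. Comparing $e=3w$ with $e=4w$ shows that there are at most $C|B|$ particles at $e=3w$. So $\mathcal T_B$ has at most $C|B|$ points in $[-3w,3w]$.

Adding $s$ to all $\omega_x$ in $B$ translates $\mathcal T_B$ by $ws$. The cube of disorder values is swept out by diagonal lines starting from its $|B|$ lower faces. Integrating along these lines, in the spirit of [19], gives

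$$\mathbb P\big({\rm dist}(e,\mathcal T_B)<\delta\big)\le C|B|^2\delta/w\qquad(|e|\le w,\ \delta\le w). \tag{12}$$

The system with the barrier value on all sites obeys (6) with decay rate $\kappa=c\sqrt w$. Comparing with it by Lemma 1, we find that ${\rm dist}(e,\mathcal T_B)\ge\delta$ implies

$$\Gamma_B(x,z)\le C|B|(w\delta)^{-1}e^{-\kappa\,{\rm dist}(z,B\cup\{x\})}. \tag{13}$$

Call $B$ *$m$-good at $x$* if $e\notin\mathcal T_B$ and

$$\sum_{z\notin B}\Gamma_B(x,z)e^{m|x-z|}\le\tfrac12 .$$

Consider any system whose potential equals $w\omega-e$ on $B$. Fix $y\notin B$ and put $F(z)=\Gamma(z,y)+\delta_{zy}$. All our potentials differ by less than one, so Lemma 1 gives, for $x\in B$,

$$F(x)\le\sum_{z\notin B}\Gamma_B(x,z)F(z)\le\tfrac12\max_{z\notin B}e^{-m|x-z|}F(z). \tag{14}$$

The second inequality requires $B$ to be $m$-good at $x$.

**Lemma 6.** *For a suitable $C_1$ there is $m\ge cw^2$ such that, for all $e\in\mathcal I$ and all $R\le L/10$ large enough given $w$,*

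$$\mathbb P\big(B_R(x)\text{ is not }m\text{-good at }x\big)\le\exp\big(-e^{c\sqrt{\ln R}}\big).$$

*Proof.* Fix a large integer $Y$. Put $R_0=\ell\lceil\lambda^2\rceil$, $R_{-1}=\lfloor R_0/Y\rfloor$, $Y_k=2^kY$ and $R_{k+1}=Y_kR_k$. The *core* of a box of radius $R_k$ is the concentric box of radius $R_{k-1}$. The box is *bad* unless it is $m_k$-good throughout its core. Let $p_k$ be the probability of this.

At the initial scale, use a partition at scale $\ell$. At most $C\lambda^6$ of its cubes meet $B$. With probability $1-C\lambda^6p$, all of them have $e_Q\ge e_*+C_1\eta$. The barrier only raises the potential. So (P2), (P3) and (5) give $M\ge\eta$ for the reference system, if $C_1$ is large. By (6), $p_0\le C/\lambda$ with $m_0=c/\ell$.

For the induction step, write $R=R_k$ and $m=m_k$. Take any $R'\in[R_{k+1},R_{k+2}]$ and $B'=B_{R'}(0)$. Cover $B'$ by the cores of at most $CY_k^9$ boxes of radius $R$. Put $\delta=\exp[-(R/\ell)^{2/3}]$, and assume the following.

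* No two disjoint boxes of the cover that lie in $B'$ are bad.
* The point $e$ is at distance at least $\delta$ from the transition points of $B'$ and of each box of radius $5R$ concentric with a box of the cover.

By independence and (12), this fails with probability at most

$$CY_k^{18}p_k^2+\exp[-\tfrac12(R/\ell)^{2/3}]. \tag{15}$$

Since $R/\ell\ge\lambda^2Y^k$, every factor $(R'/w)^C/\delta$ below is at most $e^{mR}$. Also $\kappa\ge2m$.

Work in the reference system of $B'$ and fix $y\notin B'$. Define

$$X=\{z:|z|>R'-10R\},\qquad F_X(z)=\max_{z'\in X}e^{-m|z-z'|}F(z').$$

The cores of all bad boxes in $B'$ lie in one box $D=B_{3R}(x_0)$. Iterating (14) until $D\cup X$ is reached gives

$$F(z)\le\max\{F_X(z),\,e^{-m\,{\rm dist}(z,D)}Z\},\qquad Z=\max_DF .$$

If there is no bad box, or if $D\subset X$, then $F\le F_X$. Otherwise $D^+=B_{5R}(x_0)$ lies in $B'$. By (13) and the first inequality in (14),

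$$Z\le e^{mR}\max_{z\notin D^+}e^{-m\,{\rm dist}(z,D^+)}F(z)\le\max\{e^{6mR}F_X(x_0),\,e^{-mR}Z\}.$$

Thus $F\le e^{9mR}F_X$ in every case.

For $z\in X$, (13) gives $F(z)\le e^{mR}e^{-m\,{\rm dist}(y,B'\cup\{z\})}$. For $|x|\le R$ we have

$$|x-z|+{\rm dist}(y,B'\cup\{z\})\ge|x-y|-12R .$$

Hence $\Gamma_{B'}(x,y)\le e^{-m(|x-y|-22R)}$. Summing over $y$ shows that $B'$ is $m_{k+1}$-good on $B_R(0)$, with $m_{k+1}=m_k(1-C/Y_k)$. For large $Y$, all $m_k\ge m_0/2$.

Choose a large constant $C'$. Starting from $p_0\le C/\lambda$, (15) gives $C'Y_k^{18}p_k\le e^{-2^k}$ by induction. The failure probability for every $R'\in[R_{k+1},R_{k+2}]$ is then at most $e^{-2^{k+1}}$. Since $\ln R_{k+2}\le Ck^2$ for large $k$, the lemma follows with $m=m_0/2$. ∎

*Proof of the Theorem.* We first treat all chemical potentials at once, by an argument like that of [20]. Consider radii $R_L/6\le R\le L/10$, and call a box good if it is $m$-good at its center. By Lemma 6, the failure probability at fixed $e$ is below $L^{-100}$. By Markov's inequality, with probability tending to one, every such box is good outside a subset of $\mathcal I$ of measure less than $L^{-50}$.

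Between consecutive points of $\mathcal T_B$, the propagator $g_B$ depends on $e$ only through the factor $e^{e\tau}$. So $\Gamma_B$ is convex in $e$ there, and the good values form an interval. Hence any $e\in[-3w/4,e_*]$ at which $B$ is not good lies within $L^{-50}$ of $\mathcal T_B$.

For two disjoint boxes, independence and (12) show that their transition points in $[-w,w]$ come within $2L^{-50}$ of each other with probability at most $CL^{-41}/w$. There are at most $L^7$ pairs of boxes of equal radius. Therefore, with probability tending to one:

> *For every $e\in[-3w/4,e_*]$, at least one of any two disjoint boxes of equal radius $R\in[R_L/6,L/10]$ is good.*

By Lemma 3 the ground state is the vacuum for $e\le-2w/3$. By Lemmas 2 and 5, for every even $N\le n_*L^3$, the state $\Psi_N$ is the unique ground state on an open subinterval of $[-3w/4,e_*]$ that ends at $\hat e_N$. Let $|x-y|\ge R_L$ and $R=\lfloor|x-y|/5\rfloor$.

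For (a), choose $e$ in this subinterval. By symmetry we may assume that $B=B_R(x)$ is good. Then (2) and $g\le1$ give

$$g(x,y;0)\le g_B(x,y;0)+\tfrac12e^{-mR}.$$

Compare the reference system with the constant barrier, whose equal-time propagator vanishes for $x\ne y$. By (2) and (6), $g_B(x,y;0)\le C|B|w^{-1}e^{-\kappa R}\le\frac12e^{-mR}$. Squaring proves (a).

For (b), let $y=z_N$ maximize $a_y$. Along some sequence $e\uparrow\hat e_N$, the same one of $B_R(x)$ and $B_R(y)$ is good. Multiply (14) by $\hat e_N-e$ and use (4).

If the good box were $B_R(y)$, we would obtain $\sqrt{a_xa_y}\le\frac12e^{-mR}\sqrt{a_xa_y}$, which is impossible. So it is $B_R(x)$, and $\sqrt{a_xa_y}\le\frac12e^{-mR}a_y$. Since $a_y\le1$, we get $|\delta\rho_x|\le2a_x\le e^{-2mR}$.

Finally, $\sum_x\delta\rho_x=2$, and all but $o(1)$ of this sum lies within distance $R_L$ of $z_N$. Cauchy-Schwarz gives the bound on $\xi_N$. ∎

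The radius $R_L$ is only the cost of treating all sites and all $N$ together. At fixed $e\in\mathcal I$, the argument for (a) gives exponential decay between two given distant sites, with a failure probability bounded by Lemma 6 independently of $L$.

The density $n_*$ has a simple heuristic explanation, essentially that of [5]. In the units of $\mathcal H$, the disorder creates wells of size $\ell\sim w^{-2}$ and depth $\ell^{-2}$. The repulsion between $\nu$ pairs in a well is about $\nu\ell^{-3}$ per pair, so each well holds $\nu\sim\ell$ pairs. The wells fill up at density $\ell^{-2}\sim w^4$. A free-fermion level holds only two particles, so the corresponding one-particle wells fill up at the Ioffe-Regel density $(W/t)^6$.

At fixed $U$ and density $n_*$, the free gas therefore has $k_Fl\sim(t/W)^{2/3}$ up to logarithms, where $l$ is its mean free path. It should be an increasingly good metal as $W\to0$. In this regime the attraction localizes mainly by allowing many pairs to share one well, whereas [2] attributed the effect to the doubled mass.

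In conclusion, the BLS phase conjectured in [2] exists in the three-dimensional Hubbard model for every attraction that binds a pair. It extends to within a logarithmic factor of the predicted critical density, and the localization length is at most of order $w^{-2}$. The theorem concerns low densities, with unoptimized constants, and does not cover the two-dimensional quarter-filled samples of [2]. We have not proved superconductivity above $n_*$. The metallic character of the free system is a theorem in the regime covered by [10]; at fixed $U$ it rests on the Ioffe-Regel estimate.

---

[1] P. W. Anderson, J. Phys. Chem. Solids **11**, 26 (1959); M. Ma and P. A. Lee, Phys. Rev. B **32**, 5658 (1985).

[2] B. Srinivasan and D. L. Shepelyansky, arXiv:cond-mat/0102055.

[3] B. Srinivasan, G. Benenti and D. L. Shepelyansky, arXiv:cond-mat/0203508.

[4] J. Lages and D. L. Shepelyansky, arXiv:cond-mat/9911461; F. Stellin and G. Orso, arXiv:2004.03506.

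[5] G. M. Falco, T. Nattermann and V. L. Pokrovsky, arXiv:0811.1269.

[6] B. I. Shklovskii, arXiv:0710.3158; S. Gopalakrishnan, arXiv:1212.0547.

[7] M. Aizenman and S. Warzel, Commun. Math. Phys. **290**, 903 (2009); V. Chulaevsky and Y. Suhov, Math. Phys. Anal. Geom. **12**, 117 (2009).

[8] A. Elgart, Duke Math. J. **146**, 331 (2009).

[9] A. Klein and J. F. Perez, Commun. Math. Phys. **128**, 99 (1990); V. Mastropietro, Phys. Rev. Lett. **115**, 180401 (2015); R. Seiringer and S. Warzel, arXiv:1512.05282.

[10] F. Yang and J. Yin, arXiv:2612.36895.

[11] E. H. Lieb, Phys. Rev. Lett. **62**, 1201 (1989).

[12] C. Rayudu, T. Misawa, A. Zhao and J. Takahashi, arXiv:2609.23942.

[13] N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant and T.-D. Vuong, arXiv:2004.07220.

[14] E. H. Lieb and A. D. Sokal, Commun. Math. Phys. **80**, 153 (1981).

[15] M. Hoffmann-Ostenhof and T. Hoffmann-Ostenhof, Phys. Rev. A **16**, 1782 (1977); *Stability and thermodynamic limit of $N+M$ fermion systems with point interactions*, arXiv:2612.22150.

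[16] A. Black, R. Drogin and F. Hernández, *Self-consistent equations and quantum diffusion for the Anderson model*, preprint (2025).

[17] M. Ledoux, *The Concentration of Measure Phenomenon* (AMS, 2001).

[18] H. von Dreifus and A. Klein, Commun. Math. Phys. **124**, 285 (1989).

[19] P. Stollmann, Arch. Math. **75**, 307 (2000).

[20] A. Elgart, M. Tautenhahn and I. Veselić, Ann. Henri Poincaré **12**, 1571 (2011).
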